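# An elementary proof of the Catalan formula for two-dimensional Weyl modules and of the $(n+1)^{n-1}$ theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Loktev showed that the local Weyl module of highest weight $n\omega_1$ over $\mathfrak{sl}_{r+1}\otimes\mathbb C[x,y]$ has dimension equal to a higher Catalan number, and they found its weight multiplicities. Their proof rests on Haiman's theorem on diagonal coinvariants, which was proved using the geometry of Hilbert schemes. We give a short elementary proof of both theorems. The main step is an upper bound for the diagonal coinvariants, obtained from one explicit family of relations and Bézout's theorem.

## 1. Introduction

### Statements

Throughout, $n\ge1$, $[n]=\{1,\dots,n\}$, $\mathbb N=\{0,1,2,\dots\}$, and $\mathfrak S_n$ is the symmetric group.

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be a complex semisimple Lie algebra, and let $A$ be the coordinate ring of an affine variety. Fix distinct points $z_1,\dots,z_s$ of the variety and dominant weights $\lambda_1,\dots,\lambda_s$ with sum $\lambda$. Consider $\mathfrak g\otimes A$-modules generated by a vector $w$ with

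$$
(\mathfrak n_+\otimes A)\,w=0,\qquad (h\otimes P)\,w=\sum_t\lambda_t(h)P(z_t)\,w\quad(h\in\mathfrak h,\ P\in A).\tag{1}
$$

Such a module is *integrable* if it has finitely many $\mathfrak h$-weights. The *local Weyl module* is the universal integrable module of this kind [CP, FL1]. It exists for the following reason. The set of weights of an integrable module is stable under the Weyl group, so it lies in the finite set $\{\mu:w_0\lambda\le\mu\le\lambda\}$, where $w_0$ is the longest element. So one takes the module presented by (1) and divides by the submodule generated by all other weight spaces. For a single point we write $W_A(\lambda;z)$.

Let $\mathcal A_n$ be the set of $c\in\mathbb N^n$ with $c_1+\dots+c_n=n$ and $c_1+\dots+c_k\ge k$ for all $k\in[n]$. Given $r\geq 1$, a *Raney set* is a subset $H\subset[(r+1)(n+1)]$ of size $n+1$ such that $|H\cap[k]|\ge k/(r+1)$ for all $k\le(r+1)(n+1)$.

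The following is the main theorem of [FL1, §3.3], together with its corollaries.

**Theorem A (Feigin–Loktev).** *Let $\mathfrak g=\mathfrak{sl}_{r+1}$, $V=\mathbb C^{r+1}$ and $W_n=W_{\mathbb C[x,y]}(n\omega_1;0)$. For $i_0,\dots,i_r\in\mathbb N$ with sum $n$, put $\mu=(i_0-i_1,\dots,i_{r-1}-i_r)$.*

*(a) As a $\mathfrak g$-module, $W_n\cong\bigoplus_{c\in\mathcal A_n}\Lambda^{c_1}V\otimes\dots\otimes\Lambda^{c_n}V$.*

*(b) The dimension of $W_n$ is the number of Raney sets. The dimension of the weight space $W_n^\mu$ is the number of Raney sets having exactly $i_j$ elements congruent to $j+1$ modulo $r+1$, for each $j=1,\dots,r$.*

*(c) Explicitly,*

$$
\dim W_n=\frac{((r+1)(n+1))!}{(n+1)!\,(r(n+1)+1)!},\qquad \dim W_n^\mu=\frac1{n+1}\prod_{j=0}^r\binom{n+1}{i_j}.
$$

*(d) On a smooth affine surface, the local Weyl module with weights $n_1\omega_1,\dots,n_s\omega_1$ at distinct points is isomorphic to $W_{n_1}\otimes\dots\otimes W_{n_s}$ as a $\mathfrak g$-module.*

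For $r=1$, the numbers in (c) are the Catalan and Narayana numbers.

The difficulty of Theorem A lies in the next result, which [FL1] quotes and which we prove. Put

$$
R=\mathbb C[x_1,\dots,x_n,y_1,\dots,y_n],\qquad I=\Big(\sum_{k=1}^n x_k^by_k^c\ :\ b+c\ge1\Big),\qquad D_n=R/I.
$$

By a classical theorem of Weyl, which we do not need, $I$ is the ideal generated by all diagonal $\mathfrak S_n$-invariants without constant term.

A *parking function* is a map $f:[n]\to[n]$ whose $j$-th smallest value, counted with multiplicity, is at most $j$ for every $j$. The group $\mathfrak S_n$ acts on the set $\mathrm{PF}_n$ of parking functions by permuting the domain. It is classical that $|\mathrm{PF}_n|=(n+1)^{n-1}$.

**Theorem B (Haiman).** *As an $\mathfrak S_n$-module, $D_n\cong\mathbb C\mathrm{PF}_n\otimes\mathrm{sgn}$.*

### Previous proofs

Haiman proved Theorem B in [H2]. He used vanishing theorems on the Hilbert scheme of points in the plane, building on the polygraph and $n!$ theorems of [H1].

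The lower bound $\dim D_n\ge|\mathrm{PF}_n|$ has easier proofs. Gordon [Go] obtained it from rational Cherednik algebras, and Feigin and Loktev [FL2] obtained it by an elementary deformation.

To my knowledge, all previous proofs of the upper bound depend on Haiman's geometry. Carlsson and Oblomkov [CO] constructed a monomial basis of $D_n$ using affine Springer fibres, and their proof uses [H2]. Griffeth [Gr] recently gave a short proof of the $n!$ theorem using Cherednik algebras, but that paper does not prove the upper bound for $D_n$.

### What is new

The new contribution is a direct proof that $\dim D_n\le|\mathrm{PF}_n|$, given in Section 2. Its only input is the following textbook form of Bézout's theorem. We write $[d]_q=1+q+\dots+q^{d-1}$, with $[0]_q=0$.

> **Fact.** If $g_1,\dots,g_n\in\mathbb C[x_1,\dots,x_n]$ are homogeneous of positive degrees $d_1,\dots,d_n$ and have no common zero other than the origin, then $\mathbb C[x]/(g_1,\dots,g_n)$ has Hilbert series $\prod_i[d_i]_q$. In particular, its dimension is $\prod_i d_i$.

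This holds because such polynomials form a regular sequence [BH, §2.1]. Section 2 replaces all use of [H1, H2] in the proof of Theorem A. No Hilbert schemes, Macdonald polynomials, Cherednik algebras or $n!$ theorem are needed. The argument also yields the bigraded Hilbert series of $D_n$.

Several ideas are borrowed.

- Filtering $D_n$ by monomials in $y$ is the strategy of [CO], which builds on Garsia–Stanton [GS].
- The numbers $d_i$ below are the "schedules" of Haglund and Loehr [HL], and Lemma 3 is their count.
- The polynomials $g_i$ are modelled on the Hessenberg relations of [AHHM].
- Section 3 is the deformation of [FL2], carried out directly on $D_n$.
- Propositions 5 and 6 are results of [FL1], extending [CP]. We give a shorter proof of the first and a condensed version of the original proof of the second.

All of these ingredients are proved below. No result of the papers just cited is assumed.

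## 2. The upper bound

Fix an exponent vector $a\in\mathbb N^n$, and write $y^a=\prod_i y_i^{a_i}$. Define the *height* of an index $i\in[n]$ and the *energy* of $a$ by

$$
h_i=a_i-\frac in,\qquad \mathcal E(a)=\sum_i h_i^2 .
$$

The heights are distinct modulo $\mathbb Z$ and are all at least $-1$. Moreover, $h_i<0$ if and only if $a_i=0$. The words "higher" and "lower" will always refer to heights.

Put $\epsilon_i=1$ if $a_i=0$, and $\epsilon_i=0$ otherwise. Define

$$
U_i=\{k:h_k\ge h_i\},\qquad N_i=\{l:h_i-1<h_l<h_i\},
$$

$$
F_i(u)=u^{\epsilon_i}\prod_{l\in N_i}(u-x_l),\qquad g_i=\sum_{k\in U_i}F_i(x_k)\in\mathbb C[x].
$$

The polynomial $g_i$ is homogeneous of degree $d_i(a)=|N_i|+\epsilon_i$.

**Lemma 1.** *Modulo $I$, the element $g_i\,y^a$ is a $\mathbb C[x]$-linear combination of monomials $y^b$ with $\mathcal E(b)<\mathcal E(a)$.*

*Proof.* By the definition of $I$,

$$
\sum_{k=1}^n\Phi(x_k,y_k)\in I\quad\text{for every }\Phi\in R[u,v]\text{ with }\Phi(0,0)=0.\tag{2}
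$$

Note also that $F_i(x_l)=0$ for $l\in N_i$.

Suppose $a_i=0$. Then $U_i\cup N_i=[n]$ and $F_i(0)=0$. So $g_i=\sum_{k=1}^nF_i(x_k)$, which lies in $I$ by (2).

Now suppose $a_i\ge1$. Put $U=U_i$, $m=|U|$ and $K=[n]\setminus N_i$. For $T\subset[n]$, let $y_T=\prod_{k\in T}y_k$, and let $e_j(T)$ be the $j$-th elementary symmetric polynomial in the variables $y_k$, $k\in T$. Consider

$$
\rho=\sum_{\substack{T\subset K\\ |T|=m}}y_T\sum_{k\in T}F_i(x_k)=\sum_{k\in K}F_i(x_k)\,y_k\,e_{m-1}(K\setminus\{k\}).
$$

For $k\in K$ we have $e_{m-1}(K\setminus\{k\})=\sum_{j=0}^{m-1}(-y_k)^je_{m-1-j}(K)$. For $k\notin K$ we have $F_i(x_k)=0$. Hence $\rho\in I$, by (2) applied to

$$
\Phi(u,v)=F_i(u)\,v\sum_{j=0}^{m-1}(-v)^j\,e_{m-1-j}(K).
$$

Every $k\in U$ has $h_k\ge h_i\ge0$, so $y_U$ divides $y^a$. Multiply $\rho$ by $y^a/y_U$. The term $T=U$ becomes $g_iy^a$. Any other term becomes a $\mathbb C[x]$-multiple of $y^b=y^ay_T/y_U$, and

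$$
\mathcal E(b)-\mathcal E(a)=\sum_{l\in T\setminus U}(2h_l+1)-\sum_{k\in U\setminus T}(2h_k-1).
$$

The two sums have the same positive number of terms. Each $l$ in the first sum lies outside $U_i\cup N_i$, so $h_l<h_i-1$. Each $k$ in the second has $h_k\ge h_i$. Thus $2h_l+1<2h_i-1\le2h_k-1$, and $\mathcal E(b)<\mathcal E(a)$. ∎

**Lemma 2.** *The polynomials $g_1,\dots,g_n$ have no common zero in $\mathbb C^n\setminus\{0\}$.*

*Proof.* Specialize $(x_1,\dots,x_n)$ to a nonzero point of $\mathbb C^n$. Call an index $k$ *active* if $F_k(x_k)\ne0$. The lowest $k$ with $x_k\ne0$ is active, so there is a highest active index $i$. We claim that

$$
F_i(x_k)\in\{0,\ F_i(x_i)\}\qquad\text{for all }k\in U_i\cup N_i .
$$

We use induction on the height of $k$. The claim is clear for $k\in N_i\cup\{i\}$. If $h_k>h_i$, then $F_k(x_k)=0$, which leaves two cases.

- We have $x_k=x_l$ for some $l\in N_k$. Then $h_k>h_l>h_k-1>h_i-1$. So $l\in U_i\cup N_i$, and the induction hypothesis applies to $l$.
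- We have $x_k=0$ and $\epsilon_k=1$. Then $h_i<h_k<0$. So $\epsilon_i=1$ and $F_i(x_k)=0$.

This proves the claim. Since $i\in U_i$, the value of $g_i$ is a positive integer multiple of $F_i(x_i)$. It is therefore nonzero. ∎

**Lemma 3.** $\displaystyle\sum_{a\in\mathbb N^n}\prod_{i=1}^nd_i(a)=|\mathrm{PF}_n|.$

*Proof.* Fix $a$. Call a list $(i_1,i_2,\dots)$ of distinct indices *admissible* if it is empty, or if $h_{i_1}<0$ and $h_{i_{j+1}}<h_{i_j}+1$ for all $j$.

Deleting the highest entry of an admissible list leaves an admissible list. So every admissible ordering of $[n]$ is built uniquely by inserting the indices from lowest to highest, keeping the list admissible. The index $i$ can be inserted immediately after any element of $N_i$, or at the front if $h_i<0$, and nowhere else. Hence there are $\prod_id_i(a)$ admissible orderings of $[n]$.

Given $a$ and an ordering $(i_1,\dots,i_n)$ of $[n]$, define $f(i_j)=j-a_{i_j}$. The condition $h_{i_{j+1}}<h_{i_j}+1$ becomes

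$$
f(i_j)+\frac{i_j}n<f(i_{j+1})+\frac{i_{j+1}}n .
$$

This says that the ordering sorts the pairs $(f(i),i)$ lexicographically. The remaining conditions, $h_{i_1}<0$ and $a\in\mathbb N^n$, say together that $f(i_1)=1$ and $f(i_j)\le j$ for all $j$. Thus the pairs consisting of a vector $a$ and an admissible ordering correspond bijectively to parking functions. ∎

Now put $Q_a=\mathbb C[x]/(g_1,\dots,g_n)$. If some $d_i(a)=0$, then $g_i=|U_i|$ is a nonzero constant and $Q_a=0$. Otherwise Lemma 2 and the Fact apply. In both cases $Q_a$ has Hilbert series $\prod_i[d_i(a)]_q$.

Only finitely many $a$ have energy below any given bound. So we can enumerate $\mathbb N^n$ as $a^1,a^2,\dots$ in order of weakly increasing energy. Filter $D_n$ by the $\mathbb C[x]$-submodules generated by $y^{a^1},\dots,y^{a^j}$. This filtration is exhaustive. Its $j$-th subquotient is generated by $y^{a^j}$, and by Lemma 1 it is a quotient of $Q_{a^j}$. With Lemma 3 we obtain

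$$
\dim D_n\le\sum_a\dim Q_a=\sum_a\prod_id_i(a)=|\mathrm{PF}_n|.\tag{3}
$$

*Example.* For $n=3$ and $a=(0,1,1)$, we have

$$
g_1=x_1+x_2+x_3,\qquad g_2=(x_2-x_1)(x_2-x_3),\qquad g_3=x_2+x_3-2x_1 .
$$

The vectors $a$ with $Q_a\ne0$ are $000$, $001$, $010$, $011$, $101$ and $012$. They contribute $6+4+2+2+1+1=16$.

## 3. The lower bound and the proof of Theorem B

Let $u_1,\dots,u_n$ be a basis of $\mathbb C^n$, and put $u_0=0$. Define operators by $Xu_j=u_{j-1}$ and $Yu_j=ju_j$, so that $[X,Y]=X$. Let $X_k$ and $Y_k$ denote these operators acting on the $k$-th factor of $(\mathbb C^n)^{\otimes n}$. Write $u_f=u_{f(1)}\otimes\dots\otimes u_{f(n)}$, and put

$$
M=\operatorname{span}\{u_f:f\in\mathrm{PF}_n\}\cong\mathbb C\mathrm{PF}_n,\qquad \delta=\sum_{\sigma\in\mathfrak S_n}\mathrm{sgn}(\sigma)\,u_\sigma\in M .
$$

Parking functions are exactly the maps $[n]\to[n]$ that are bounded above pointwise by a permutation. So $M$ is stable under all $X_k$ and $Y_k$. It is also generated by $\delta$ under these operators. Indeed, polynomials in the $Y_k$ separate the terms $u_\sigma$ of $\delta$, and the $X_k$ then produce every $u_f$ with $f\in\mathrm{PF}_n$.

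Let $M_d$ be the span of all words of length at most $d$ in the $X_k,Y_k$, applied to $\delta$. These spaces form an $\mathfrak S_n$-stable filtration of $M$. The commutator of any two of our operators is $0$ or $\pm X_k$, so the induced degree-one operators on $\operatorname{gr}M$ commute. Thus $\operatorname{gr}M$ is an $R$-module generated by $\delta$, with $x_k,y_k$ acting through $X_k,Y_k$.

Since $\delta$ spans the top exterior power of $\mathbb C^n$,

$$
\sum_kX_k^bY_k^c\,\delta=\operatorname{tr}(X^bY^c)\,\delta\in M_0 .
$$

For $b+c\ge1$, this vector is zero in $M_{b+c}/M_{b+c-1}$. Hence $I$ annihilates $\delta$ in $\operatorname{gr}M$, and $p\mapsto p\,\delta$ gives an $\mathfrak S_n$-equivariant surjection

$$
D_n\otimes\mathrm{sgn}\longrightarrow\operatorname{gr}M\cong\mathbb C\mathrm{PF}_n .
$$

By (3) it is an isomorphism. This proves Theorem B. ∎

In particular, equality holds in (3), so each subquotient in Section 2 is isomorphic to the corresponding $Q_a$. This gives the formula conjectured in [HL], which was first proved by combining [H2] with the shuffle theorem [CM].

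**Corollary 4.** *If $q$ records the degree in $x$ and $t$ the degree in $y$, then $D_n$ has Hilbert series*

$$
\sum_{a\in\mathbb N^n}t^{a_1+\dots+a_n}\prod_{i=1}^n[d_i(a)]_q .
$$

## 4. From coinvariants to Weyl modules

Let $\mathfrak g=\mathfrak{sl}_{r+1}$. Let $v_0,\dots,v_r$ be the standard basis of $V$, with $v_0$ of highest weight, and let $E_{ij}$ be the matrix units. A subscript $\mathfrak S_n$ denotes the largest quotient on which $\mathfrak S_n$ acts trivially.

**Proposition 5.** *As $\mathfrak g\otimes\mathbb C[x,y]$-modules, $W_n\cong(V^{\otimes n}\otimes D_n)_{\mathfrak S_n}$.*

*Proof.* Put $A=\mathbb C[x,y]$, $L=V\otimes A$ and $\mathfrak a=\mathfrak{gl}_{r+1}\otimes A$. Write $v_j$ for $v_j\otimes1$. For $u\in L$, let $C_j(u)\in\mathfrak a$ be the matrix whose $j$-th column is $u$ and whose other columns are zero.

*Step 1: a basis of $\operatorname{Sym}^mL$.* The Lie algebra $\mathfrak a$ acts on the symmetric algebra of the complex vector space $L$ by derivations. For $1\le k\le m$, the Leibniz rule gives

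$$
C_j(u_1)\cdots C_j(u_k)\,v_j^m\equiv\frac{m!}{(m-k)!}\,u_1\cdots u_k\,v_j^{m-k}\pmod{v_j^{m-k+1}\operatorname{Sym}^{k-1}L}.
$$

Choose an ordered basis $\mathcal B_j$ of a complement to $\mathbb Cv_j$ in $L$. By triangularity, for each fixed $j$ the vectors

$$
C_j(u_1)\cdots C_j(u_k)\,v_j^m\qquad(0\le k\le m,\quad u_1\le\dots\le u_k\text{ in }\mathcal B_j)\tag{4}
$$

form a basis of $\operatorname{Sym}^mL$.

*Step 2: a presentation of $\operatorname{Sym}^nL$.* Let $G$ be the $\mathfrak a$-module with one generator $w$ and the relations

$$
\xi w=0\ \text{ whenever }\xi v_0=0,\qquad E_{00}w=nw,\qquad E_{10}^{\,n+1}w=0.\tag{5}
$$

The vector $v_0^n$ satisfies these relations. We show that the resulting map $G\to\operatorname{Sym}^nL$ is an isomorphism.

Let $G_k$ be the span of all products of at most $k$ elements of $\mathfrak a$, applied to $w$. By the Poincaré–Birkhoff–Witt theorem and (5), $G_k$ is spanned by the ordered monomials of length at most $k$ in the $C_0(u)$, $u\in\mathcal B_0$, applied to $w$. In particular, there is a well-defined surjection

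$$
\phi:\operatorname{Sym}^{n+1}L\to G_{n+1}/G_n,\qquad u_1\cdots u_{n+1}\mapsto C_0(u_1)\cdots C_0(u_{n+1})\,w .
$$

Suppose $\xi\in\mathfrak a$ kills $v_0$. Then $\xi$ kills $w$, so it preserves every $G_k$. The element $[\xi,C_0(u)]-C_0(\xi u)$ also kills $v_0$, so it too preserves every $G_k$. It follows that $\phi$ commutes with $\xi$.

In particular, $\phi$ commutes with every $C_1(u)$. Also $\phi(v_1^{n+1})=0$, because $C_0(v_1)=E_{10}$. By (4) with $j=1$ and $m=n+1$, we conclude that $\phi=0$.

Hence $G_{n+1}=G_n$, and so $G=G_n$. Our spanning set of $G_n$ maps to the basis (4) with $j=0$ and $m=n$. Therefore $G\cong\operatorname{Sym}^nL$.

*Step 3: the local module.* Let $\mathfrak m=(x,y)\subset A$, and put

$$
\overline G=\operatorname{Sym}^nL\,/\,(\mathrm{Id}\otimes\mathfrak m)\operatorname{Sym}^nL .
$$

The central element $\mathrm{Id}\otimes P$ acts on $\overline G$ by the scalar $nP(0)$. So $\overline G$ is generated by $v_0^n$ over $\mathfrak g\otimes A$, and it is clearly integrable. The generator satisfies (1), because $E_{ij}\otimes P$ kills it for $j\ge1$, while $E_{00}\otimes P$ acts on it as $\mathrm{Id}\otimes P$ does. This gives a map $W_n\to\overline G$.

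Conversely, make $W_n$ an $\mathfrak a$-module by letting $\mathrm{Id}\otimes P$ act by $nP(0)$. We check (5) for its generator $w$. By (1),

$$
(E_{ij}\otimes P)w=0\quad(i<j),\qquad (E_{jj}\otimes P)w=\delta_{j0}\,nP(0)\,w .
$$

It remains to see that $E_{10}^{\,n+1}w=0$, and that $(E_{ij}\otimes P)w=0$ for $i>j\ge1$. In each case, the reflection in the corresponding positive root $\alpha$ sends the weight of the vector to $n\omega_1+\alpha$. This is not a weight of $W_n$, so the vector is zero.

Step 2 now gives a map $\overline G\to W_n$. The two maps preserve the generators, so they are mutually inverse.

Finally, $\operatorname{Sym}^nL=(V^{\otimes n}\otimes R)_{\mathfrak S_n}$, and on this space $\mathrm{Id}\otimes x^by^c$ acts as multiplication by $\sum_kx_k^by_k^c$. Hence $\overline G=(V^{\otimes n}\otimes D_n)_{\mathfrak S_n}$. ∎

## 5. Proof of Theorem A (a)–(c)

**(a)** By Proposition 5 and Theorem B, there is an isomorphism of $\mathfrak g$-modules

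$$
W_n\cong(V^{\otimes n}\otimes\mathbb C\mathrm{PF}_n\otimes\mathrm{sgn})_{\mathfrak S_n}.
$$

The orbits of $\mathfrak S_n$ on $\mathrm{PF}_n$ are indexed by $c\in\mathcal A_n$, where $c_k=|f^{-1}(k)|$. The orbit indexed by $c$ has stabilizer $\prod_k\mathfrak S_{c_k}$, so it contributes $\bigotimes_k\Lambda^{c_k}V$.

**(b)** Write $v_{r+1}=v_0$. By (a), $W_n$ has a weight basis indexed by the sequences $(B_1,\dots,B_n)$ of subsets of $[r+1]$ with $(|B_1|,\dots,|B_n|)\in\mathcal A_n$. Such a basis vector has weight $\mu$ exactly when each $j\in[r]$ lies in $i_j$ of the sets, and then $r+1$ lies in $i_0$ of them. To this sequence associate

$$
H=\{1\}\cup\{(r+1)(k-1)+j+1\ :\ k\in[n],\ j\in B_k\}.
$$

The Raney inequalities are equivalent to $|H\cap[(r+1)k+1]|\ge k+1$ for $0\le k\le n$. For a set of size $n+1$, they force $1\in H\subset[(r+1)n+1]$, and they then read $|B_1|+\dots+|B_k|\ge k$. So our map is a bijection onto the Raney sets. For $j\in[r]$, the occurrences of $j$ correspond to the elements of $H$ congruent to $j+1$ modulo $r+1$.

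**(c)** We use the classical cycle lemma. Take any sequence $(B_1,\dots,B_{n+1})$ of subsets of $[r+1]$ with total size $n$. Exactly one of its $n+1$ cyclic rotations satisfies $|B_1|+\dots+|B_k|\ge k$ for all $k\le n$. It is the one that starts just after the first index $k\in[n+1]$ minimizing $\sum_{l\le k}(|B_l|-1)$. In that rotation the last set is necessarily empty.

There are $\prod_j\binom{n+1}{i_j}$ unrestricted sequences of weight $\mu$, and $\binom{(r+1)(n+1)}n$ unrestricted sequences in all. Dividing by $n+1$ gives both formulas. ∎

## 6. Several points and other surfaces

Here $\mathfrak g$, $A$, the points $z_t$ and the weights $\lambda_t$ are arbitrary, as in (1). Let $W$ be the local Weyl module. Let $\mathfrak m_t$ be the maximal ideal of $z_t$, and put $J=\prod_t\mathfrak m_t$. Choose $m\ge1$ with $m\ge\lambda(\alpha^\vee)$ for all positive roots $\alpha$.

**Proposition 6.** *The ideal $\mathfrak g\otimes J^m$ annihilates $W$. The module $W$ is finite-dimensional, and $W\cong\bigotimes_tW_A(\lambda_t;z_t)$.*

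*Proof.* Let $e,h,f$ be the $\mathfrak{sl}_2$-triple of a positive root, and abbreviate $f\otimes Q$ to $fQ$, and similarly for $e$. For $P\in J$ and $Q_1,\dots,Q_k\in A$, the relations (1) give

$$
(eP)(fQ_1)\cdots(fQ_k)\,w=-2\sum_{i<j}(fPQ_iQ_j)\prod_{l\ne i,j}(fQ_l)\,w .
$$

By integrability, $f^{m+1}w=0$. Applying the identity $m$ times, with $P_1,\dots,P_m\in J$, yields

$$
0=(eP_1)\cdots(eP_m)f^{m+1}w=(-1)^m\,m!\,(m+1)!\,(fP_1\cdots P_m)\,w .
$$

Together with (1), this shows that $\mathfrak g\otimes J^m$ kills $w$. Being an ideal, it kills $W$.

Thus $W=U(\mathfrak n_-\otimes A/J^m)\,w$. Since $A/J^m$ is finite-dimensional, so is every weight space of $W$. There are finitely many weights, so $\dim W<\infty$.

By the Chinese remainder theorem, $\mathfrak g\otimes A/J^m=\bigoplus_t\mathfrak g_t$, where $\mathfrak g_t=\mathfrak g\otimes A/\mathfrak m_t^m$. By the first assertion, each $W_A(\lambda_t;z_t)$ is a $\mathfrak g_t$-module. So $\bigotimes_tW_A(\lambda_t;z_t)$ is generated by the product of the generators. That vector satisfies (1), so the tensor product is a quotient of $W$.

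Conversely, $U(\mathfrak g_t)w\subset W$ is a finite-dimensional $\mathfrak g_t$-module whose generator satisfies (1) for the single pair $(\lambda_t,z_t)$. It is therefore a quotient of $W_A(\lambda_t;z_t)$. The $\mathfrak g_t$ commute with one another, so

$$
\dim W\le\prod_t\dim U(\mathfrak g_t)w\le\prod_t\dim W_A(\lambda_t;z_t).
$$

Hence the quotient map is an isomorphism. ∎

At a smooth point $z_t$ of a surface, $A/\mathfrak m_t^m\cong\mathbb C[x,y]/(x,y)^m$. By the first assertion of Proposition 6, $W_A(n_t\omega_1;z_t)\cong W_{n_t}$ as $\mathfrak g$-modules. The tensor product decomposition then gives part (d), which completes the proof of Theorem A. ∎
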